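\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=cyan]{hyperref}

\numberwithin{equation}{section}

\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{num}[equation]{}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Mob}{\mathsf{M}}
\newcommand{\AS}{\mathsf{AS}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\RGC}{\mathrm{R}\Gamma_{\mathrm{c}}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\res}{res}
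\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title{On exponential sums over primes in a fixed function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F_q$ be a finite field of odd characteristic $p$. We evaluate
the linear exponential sums in degree $n$ formed with the von Mangoldt
and M\"obius functions of $\F_q[T]$, with an error of at most
$C^nq^{(\frac12+\frac1{p+1})n+2}$. The constant $C$ is absolute, the
frequency is arbitrary, and no relation between $n$ and $p$ is
assumed. Thus, for $q$ fixed and $n\to\infty$, the exponent $3/4$
given by the Riemann hypothesis can be replaced by $1/2+\varepsilon$
once $p$ is large in terms of $\varepsilon$. The main input is a
vanishing theorem for the sign local system on the kernel of a Hankel
matrix, which we prove by stationary phase on a Berkovich polydisc.
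\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\begin{num}
{\em The classical problem: linear phases.} The sums
\[
 \sum_{m\leq X}\Lambda(m)e^{2\pi i\alpha m},\qquad
 \sum_{m\leq X}\mu(m)e^{2\pi i\alpha m}
\]
are the basic objects of the circle method for primes. Apart from a
major arc term in the first one, both are expected to be
$O(X^{1/2+\varepsilon})$ uniformly in $\alpha$. Vinogradov's minor arc
exponent $4/5$ has recently been lowered to $19/24$ by Maynard, Pandey
and Radziwi\l\l\ \cite{MPR}. Even the generalized Riemann hypothesis
is only known to give the exponent $3/4$; for the M\"obius function
this is due to Baker and Harman \cite{BH}.

Over $\F_q[T]$ the Riemann hypothesis is a theorem, so the exponent
$3/4$ is unconditional. It was obtained for the primes by Hayes
\cite{Ha} in 1966, and for the M\"obius function by Bienvenu and L\^e
\cite{BL} and by Porritt \cite{Po}. To our knowledge it has not been
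improved for any fixed $q$. Bienvenu and L\^e conjecture that the true
exponent is $1/2+\varepsilon$; see the discussion after \cite{BL}
Theorem 1. We prove this bound, for any given $\varepsilon$, over every
finite field of sufficiently large characteristic.
\end{num}

\begin{num}
{\em Function fields and Main Theorem.} Let $q$ be a power of an odd
prime $p$, and let $\cM_n$ be the set of monic polynomials of degree
$n$ in $\F_q[T]$. For $\alpha\in\F_q((1/T))$ we put
$|\alpha|=q^{\deg\alpha}$, we let $\res\alpha$ be the coefficient of
$T^{-1}$, and we put
$e(\alpha)=\exp(2\pi i\,\mathrm{Tr}_{\F_q/\F_p}(\res\alpha)/p)$. Given
$n\geq1$, Dirichlet's theorem provides a decomposition
\begin{equation}\label{eq:dirichlet}
 \alpha=\frac hg+\gamma,\qquad \deg g\leq\frac n2,\qquad
 |\gamma|<|g|^{-1}q^{-n/2},
\end{equation}
with $g$ monic and prime to $h$. The major arc term is
\[
 \mathbf{M}_n(\alpha)=
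 \begin{cases}
 \dfrac{\mu(g)}{\varphi(g)}\,e(\gamma T^n)\,q^n&\text{if }|\gamma|<q^{-n},\\[2mm]
 0&\text{otherwise.}
 \end{cases}
\]

\begin{maintheorem}
There is an absolute constant $C$ such that, for every odd prime $p$,
every power $q$ of $p$, every $n\geq1$ and every
$\alpha\in\F_q((1/T))$, we have
\begin{align*}
 (a)&&\Bigl|\sum_{f\in\cM_n}\mu(f)e(\alpha f)\Bigr|
 &\leq C^nq^{\left(\frac12+\frac1{p+1}\right)n+2};\\
 (b)&&\Bigl|\sum_{f\in\cM_n}\Lambda(f)e(\alpha f)-\mathbf{M}_n(\alpha)\Bigr|
 &\leq C^nq^{\left(\frac12+\frac1{p+1}\right)n+2}.
\end{align*}
\end{maintheorem}

The exponent is therefore $\frac12+\frac1{p+1}+\log_qC$, and we obtain
the following at once.

\begin{corollary}\label{cor:intro}
Let $\varepsilon>0$.

(1) There is $p_0(\varepsilon)$ such that, for every finite field
$\F_q$ of characteristic $p\geq p_0(\varepsilon)$, the left sides of
$(a)$ and $(b)$ are $O_q(q^{(1/2+\varepsilon)n})$, uniformly in $n$
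and $\alpha$.

(2) There is $q_0(\varepsilon)$ such that they are
$O_q(q^{(2/3+\varepsilon)n})$ whenever $p\geq5$ and
$q\geq q_0(\varepsilon)$.
\end{corollary}

Prime fields are allowed. By Parseval's identity, no bound for the sum
in $(a)$ can hold with an exponent below $1/2$. We do not prove the
conjecture in its strongest form, in which $q$ is fixed before
$\varepsilon$ is chosen. For $p=3$, or for small $q$, our bound does
not improve on the exponent $3/4$.
\end{num}

\begin{num}
{\em M\"obius sums on Bohr sets.} Write $\|\alpha\|$ for the distance
from $\alpha$ to $\F_q[T]$. For $n,k\geq0$ the Bohr set
\[
 \cB_n(\alpha,k)=\{a\in\cM_n:\|\alpha a\|<q^{-k}\}
\]
is either empty or an affine subspace of $\cM_n$. Both parts of the
Main Theorem come from the next estimate.

\begin{theorem}\label{the:bohr}
There is an absolute constant $C_1$ such that, for all $n,k\geq1$ and
all $\alpha$,
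\[
 \Bigl|\sum_{a\in\cB_n(\alpha,k)}\mu(a)\Bigr|\leq
 C_1^n\,\bigl(\#\cB_n(\alpha,k)\bigr)^{1/2}\,q^{\frac{n+k-1}{p+1}+\frac32}.
\]
\end{theorem}

The closest earlier results are those of Sawin. He proved nearly
square-root cancellation in short intervals \cite{Sa1}, which are the
Bohr sets with $\alpha=1/f$ and $f\in\cM_n$, and in progressions to
squarefree moduli \cite{Sa2}. As in his work, we express the sum
through the cohomology of a sheaf attached to the sign character, and
show that this cohomology stops not far above the middle degree. Power
savings on Bohr sets, for $q$ large in terms of $p$, were recently
obtained by Molla \cite{Mo}, who cuts the set into progressions and
applies estimates of Sawin and Shusterman such as those of \cite{SS}.
\end{num}

\begin{num}
{\em Connection with secant varieties.} The geometry behind Theorem
\ref{the:bohr} is that of a hypersurface
$\omega(\prod_{i=1}^d(T-x_i))=0$, where $\omega$ is an arbitrary
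linear form on polynomials of degree at most $d$. Its singular locus
can have dimension comparable to $d$, as one sees from the elementary
symmetric functions. A bound for that dimension is therefore of no
use. We show instead that the sign local system has no local
cohomology at polynomials having $t$ generic double roots, where $t$
is about $d/(p+1)$. The polynomials with these $t$ prescribed double
roots form a linear space of codimension $2t$, and Artin's vanishing
theorem applies to its complement.

The reason for the local vanishing is Terracini's lemma. A singular
point of the hypersurface expresses $\omega$ as a combination of
evaluations and derivatives at the multiple roots; this is the duality
of multiple root loci studied in \cite{LS}. In characteristic zero
such an expression cannot move, so it cannot involve a generic point.
In characteristic $p$ it can move, but each parameter uses up at least
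$p+1$ roots. To turn this into a statement about cohomology in the
presence of wild ramification, we need an approximate form of the
lemma over a valued field (Proposition \ref{pro:terracini}), together
with a stationary phase argument that is exact. The latter is modelled
on the usual evaluation of $p$-adic oscillatory integrals.
\end{num}

\begin{num}
{\em Structure of the paper.} Section \ref{sec:sheaf} introduces the
M\"obius sheaf and bounds its Betti numbers. In Section
\ref{sec:steps} we deduce the Main Theorem from Theorem
\ref{the:bohr}, and Theorem \ref{the:bohr} from a vanishing statement,
Proposition \ref{pro:vanishing}.

Section \ref{sec:res} reduces this statement to the local Proposition
\ref{pro:local}. Section \ref{sec:phase} reduces that in turn to
Proposition \ref{pro:terracini}, an elementary assertion about rational
functions, which is proved in Section \ref{sec:polar}.
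\end{num}

\begin{num}
{\em Notations and Conventions.} The prime $p$ is always odd. We write
$\mu$, $\Lambda$, $\varphi$ for the M\"obius, von Mangoldt and Euler
functions of $\F_q[T]$, and $\mathfrak{S}_n$ for the symmetric group.

Let $W_n$ be the space of polynomials of degree at most $n$, also
viewed as binary forms of degree $n$. Its projective space of lines
$P_n=\PP(W_n)$ is the $n$-th symmetric power of $\PP^1$. For $d\geq1$
we put
\[
 t(d)=\Bigl\lfloor\frac d{p+1}\Bigr\rfloor+2 .
\]

Cohomology is \'etale and is taken over an algebraically closed field.
The functors $f_*$, $f_!$, $f^!$ are derived, and Tate twists are
omitted. The {\em costalk} of a complex at a closed point $x$ is its
image under $i_x^!$. By duality, a constructible complex whose costalks
all vanish is zero. When we work with polynomials of degree at most
$d$, the letter $\ell$ denotes a prime with $\ell>d$ and
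$\ell\equiv1\pmod p$. No estimate depends on its choice. We fix a
nontrivial character $\F_p\to\F_\ell^\times$, and write $\AS(f)$ for
the corresponding Artin--Schreier sheaf of a function $f$.
\end{num}

\section{M\"obius sheaves and Hankel kernels}\label{sec:sheaf}

\begin{num}\label{num:sheaf}
{\em The M\"obius sheaf.} Let $\pi:(\PP^1)^n\to P_n$ be the quotient
map.

\begin{definition}
The {\em M\"obius sheaf} $\Mob_n$ is the direct summand of
$\pi_*\mathbb{Z}_\ell$ on which $\mathfrak{S}_n$ acts by the sign
character. We use the same symbol after extending scalars to
$\overline{\mathbb{Q}}_\ell$ or to $\F_\ell$.
\end{definition}

This sheaf is lisse of rank one on the locus of squarefree forms. Its
other stalks vanish, because a transposition fixes a point above them.
At a squarefree form over $\F_q$, Frobenius acts by the sign of its
permutation of the roots. So its trace at the class of a monic
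polynomial $a$ is $(-1)^{\deg a}\mu(a)$ if $\deg a\in\{n-1,n\}$, and
is zero if $\deg a\leq n-2$. On monic squarefree polynomials of degree
$n$, the sheaf $\Mob_n$ is the quadratic Kummer sheaf of the
discriminant; this is the geometric form of Pellet's formula.
\end{num}

\begin{num}
{\em Betti numbers.} We use the following weak form of a theorem of
Katz, \cite{Ka} Theorem 12; see also \cite{WZ} Section 1.3. If
$Y\subset\A^N_{\Fb}$ is defined by $r$ equations of degree at most
$4$, and $f$ is a polynomial of degree at most $4$, then the
$\overline{\mathbb{Q}}_\ell$-adic Artin--Schreier sheaf of $f$ has
compactly supported cohomology on $Y$ of total dimension at most
$18^{N+r}$.

\begin{lem}\label{lem:betti}
For every nonzero subspace $V\subset W_n$ over $\Fb$, we have, with
coefficients in $\overline{\mathbb{Q}}_\ell$,
\[
 \sum_i\dim\HH^i(\PP(V),\Mob_n)\leq2\cdot18^{6n}.
\]
\end{lem}
\begin{proof}
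Only the polynomials of degree $n$ and $n-1$ contribute, and on the
latter $\Mob_n$ agrees with $\Mob_{n-1}$. It therefore suffices to
bound by $18^{6n}$ the total dimension of
$\HH^*_{\mathrm{c}}(A,\Mob_n)$, where $A$ is an affine space of monic
polynomials of degree $n\geq1$.

The squarefree locus $A^\circ$ is isomorphic to the variety of triples
$(a,u,v)$ with $a\in A$, $\deg u\leq n-2$, $\deg v\leq n-1$ and
$ua+va'=1$. This variety is defined by $2n-1$ equations of degree at
most two. Consider the Bezoutian
\[
 \frac{a(T)a'(S)-a(S)a'(T)}{T-S}=\sum_{0\leq i,j<n}b_{ij}(a)T^iS^j .
\]
Its coefficients have degree at most two in $a$. Evaluating it at
pairs of roots gives $\det(b_{ij})=\Disc(a)$. Put
$f=\sum b_{ij}(a)z_iz_j$ on $A^\circ\times\A^n$. By the evaluation of
quadratic Gauss sums, the direct image with compact support on
$A^\circ$ of the Artin--Schreier sheaf of $f$ is geometrically
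isomorphic to $\Mob_n[-n]$. Katz's bound now applies with $N\leq4n$
and $r\leq2n$.
\end{proof}
\end{num}

\begin{num}\label{num:hankel}
{\em Hankel kernels.} Let $n,k\geq1$ and $d=n+k-1$.

\begin{definition}
The {\em Hankel kernel} of a linear form $\omega$ on $W_d$ is
\[
 V_n(\omega,k)=\{a\in W_n:\omega(ab)=0\text{ for all }b\in W_{k-1}\}.
\]
\end{definition}

If $\omega(f)=\res(\alpha f)$, then $\cB_n(\alpha,k)$ is the set of
elements of $\cM_n$ that lie in $V_n(\omega,k)$.
\end{num}

\section{Steps of the proof}\label{sec:steps}

\begin{num}
{\em Proof of $(a)$.} Assume Theorem \ref{the:bohr}, with $C_1\geq1$.
For $0\leq k\leq n$ put
\[
 \Sigma_k=\sum_{a\in\cB_{n-k}(\alpha,k)}\mu(a)e(\alpha T^ka).
\]
For $c\in\F_q$, the part of the range of summation on which
$\res(\alpha T^ka)=c$ is the Bohr set
$\cB_{n-k}(\alpha-cT^{-n-1},k+1)$. We apply Theorem \ref{the:bohr} to
these $q$ sets and use the Cauchy--Schwarz inequality. This gives
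\begin{equation}\label{eq:twisted}
 |\Sigma_k|\leq C_1^n\bigl(\#\cB_{n-k}(\alpha,k)\bigr)^{1/2}q^{\frac n{p+1}+2},
\end{equation}
the case $k=n$ being trivial. Since $\cB_n(\alpha,0)=\cM_n$, the case
$k=0$ is $(a)$.
\end{num}

\begin{num}
{\em Proof of $(b)$.} Insert $\Lambda(f)=\sum_{ab=f}\mu(a)\deg b$ and
sum over $b\in\cM_k$ first. By orthogonality,
\begin{equation}\label{eq:lambda}
 \sum_{f\in\cM_n}\Lambda(f)e(\alpha f)=\sum_{k=1}^nkq^k\Sigma_k .
\end{equation}
In \eqref{eq:dirichlet} write $s=\deg g$ and $|\gamma|=q^{-v}$, with
$v=\infty$ allowed. Then $v>s+n/2$. Put $\rho=s+\max(0,n-v)$, so that
$\rho\leq n/2$.

\begin{lem}\label{lem:lattice}
(1) If $1\leq k\leq\rho$, then $\#\cB_{n-k}(\alpha,k)=q^{n-2k}$.

(2) If $\rho<k\leq n$, then $\cB_{n-k}(\alpha,k)$ is empty when
$v\leq n$, and consists of all multiples of $g$ in $\cM_{n-k}$ when
$v>n$.
\end{lem}
\begin{proof}
For polynomials $b$ and $c$ we have
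$hb-gc=g(\alpha b-c)-gb\gamma$. If both terms on the right have
absolute value less than $1$, then $hb=gc$. In that case $g$ divides
$b$ and $\alpha b-c=\gamma b$.

(1) We must show that the $k$ linear forms
$a\mapsto\res(\alpha T^ja)$, $0\leq j<k$, are independent on
$W_{n-k-1}$. If not, there are $b\neq0$ and $c$ with $\deg b<k$ and
$|\alpha b-c|<q^{k-n}$. The observation above applies, because
$s,k\leq n/2$. Hence $s\leq\deg b<\rho$, which forces $\rho=s+n-v$.
But then $|\alpha b-c|=|\gamma b|\geq q^{s-v}\geq q^{k-n}$, a
contradiction.

(2) Let $a\in\cM_{n-k}$ and $|\alpha a-c|<q^{-k}$. The observation
applies with $b=a$, because $k>s$ and $k>s+n-v$. So $g$ divides $a$
and $|\gamma a|<q^{-k}$, and the last inequality says that $v>n$. The
converse is clear.
\end{proof}

By \eqref{eq:twisted} and part (1), the terms of \eqref{eq:lambda}
with $k\leq\rho$ contribute at most
$n^2C_1^nq^{\frac n2+\frac n{p+1}+2}$. If $v\leq n$, there are no
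other terms, and $(b)$ follows.

Suppose that $v>n$. Then $\rho=s$, and
$e(\alpha T^ka)=e(\gamma T^n)$ for every multiple $a\in\cM_{n-k}$ of
$g$. The remaining terms add up to
$e(\gamma T^n)\sum_{j<n-s}(n-j)q^{n-j}N_j$, where
\[
 G(u)=\sum_{j\geq0}N_ju^j=\sum_{g\mid a}\mu(a)u^{\deg a}
 =\mu(g)u^s(1-qu)\prod_{P\mid g}(1-u^{\deg P})^{-1}.
\]
Here $a$ is monic and $P$ is monic irreducible. The completed sum is
\[
 \sum_{j\geq0}(n-j)q^{n-j}N_j=q^n\bigl(nG(q^{-1})-q^{-1}G'(q^{-1})\bigr)
 =\frac{\mu(g)}{\varphi(g)}q^n .
\]
Comparing the product in $G$ with $(1-u)^{-s}$ gives
$|N_j|\leq(q+1)2^j$. As $q\geq3$, the terms with $j\geq n-s$
contribute $O(n2^nq^{s+1})$ with an absolute constant. Since
$s\leq n/2$, this proves $(b)$.
\end{num}

\begin{num}
{\em Proof of Theorem \ref{the:bohr}.} The remaining sections prove
the following.

\begin{proposition}\label{pro:vanishing}
Let $n,k\geq1$ and $d=n+k-1$. Let $\omega$ be a linear form on $W_d$
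over $\Fb$, and suppose that $V=V_n(\omega,k)$ is nonzero. Then, with
coefficients in $\F_\ell$,
\[
 \HH^i(\PP(V),\Mob_n)=0\qquad\text{for }i\geq\dim\PP(V)+2t(d).
\]
\end{proposition}

By Nakayama's lemma the same vanishing holds with coefficients in
$\mathbb{Z}_\ell$, hence in $\overline{\mathbb{Q}}_\ell$.

To prove Theorem \ref{the:bohr}, take $\omega(f)=\res(\alpha f)$, and
put $V_j=V_j(\omega,k)$ and $S_j=\sum_{a\in\cB_j(\alpha,k)}\mu(a)$. We
may assume that $\cB_n(\alpha,k)$ is nonempty. It then has $q^N$
elements, where $N=\dim\PP(V_n)$. By \ref{num:sheaf} and
\ref{num:hankel}, the traces of Frobenius on $\Mob_j$ at the points of
$\PP(V_j)(\F_q)$ add up to $(-1)^j(S_j-S_{j-1})$. For $1\leq j\leq n$
we have $V_j\subset V_n$. The trace formula, Deligne's bound on
weights (\cite{De2} Th\'eor\`eme 3.3.1), Lemma \ref{lem:betti} and
Proposition \ref{pro:vanishing} therefore give
\[
 |S_j-S_{j-1}|\leq2\cdot18^{6j}\,q^{(N+2t(d)-1)/2}
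 \leq2\cdot18^{6j}\,q^{\frac N2+\frac d{p+1}+\frac32}.
\]
We conclude by summing over $j$ and using $|S_0|\leq1$.
\end{num}

\section{Restriction of the M\"obius sheaf}\label{sec:res}

From now on the coefficients are $\F_\ell$. Let $\Omega$ be an
algebraically closed extension of $\Fb$ of infinite transcendence
degree. Fix a linear form $\omega$ on $W_d$ defined over $\Fb$,
possibly zero, and put $t=t(d)$. Let $\widetilde H\subset(\PP^1)^d_\Omega$
be the inverse image of $\{\omega=0\}\subset P_d$. On $\A^d$ its
equation is the symmetric polynomial
\[
 F(x)=\omega\Bigl(\prod_{i=1}^d(T-x_i)\Bigr).
\]
When $2t\leq d$, let $\Gamma\subset\mathfrak{S}_d$ be the group
generated by the transpositions $\sigma_\nu=(2\nu-1,2\nu)$ for
$1\leq\nu\leq t$. In this section we deduce Proposition
\ref{pro:vanishing} from the following local statement.

\begin{proposition}\label{pro:local}
Suppose that $2t\leq d$. Let $\bar x\in\widetilde H(\Omega)$ satisfy
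$\bar x_{2\nu-1}=\bar x_{2\nu}=y_\nu$ for $1\leq\nu\leq t$, where
$y_1,\dots,y_t\in\Omega$ are algebraically independent over $\Fb$.
Then the sign character of $\Gamma$ does not occur in the costalk of
the constant sheaf of $\widetilde H$ at $\bar x$.
\end{proposition}

\begin{num}
{\em Generic double roots.} Keep the notation of Proposition
\ref{pro:vanishing}, and extend scalars to $\Omega$, which does not
change the cohomology. Suppose that $n\geq2t$. Choose algebraically
independent $y_1,\dots,y_t\in\Omega$. Let $\iota:Z\to P_n$ be the
inclusion of the linear space of forms divisible by
$\prod_\nu(T-y_\nu)^2$. It has codimension $2t$. For a sheaf
$\mathsf{G}$ and a locally closed subset $S$, write $\mathsf{G}_S$ for
the restriction to $S$ extended by zero.

\begin{lem}\label{lem:clean}
We have $\iota^!\bigl((\Mob_n)_{\PP(V)}\bigr)=0$.
\end{lem}
\begin{proof}
Let $P=P_n\times P_{k-1}$, with first projection $\pr$, and let
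$\mathsf{G}=\pr^*\Mob_n$. Let $H\subset P$ be defined by
$\omega(ab)=0$, and let $\iota'$ be the inclusion of
$Z\times P_{k-1}$ in $P$.

The sheaf $\mathsf{G}_H$ is a direct summand of the direct image of
$\F_\ell$ under the finite map $\widetilde H\to P$. It is the summand
on which $\mathfrak{S}_n\times\mathfrak{S}_{k-1}$ acts by
$\mathrm{sgn}\boxtimes1$. Take a closed point of
$H\cap(Z\times P_{k-1})$. By ordering the roots suitably, we lift it to
a point $\bar x$ as in Proposition \ref{pro:local}. By Frobenius
reciprocity, the costalk of $\mathsf{G}_H$ at our point is the part of
the costalk at $\bar x$ on which the stabilizer of $\bar x$ acts by
$\mathrm{sgn}\boxtimes1$. The stabilizer contains
$\Gamma\subset\mathfrak{S}_n$, so this part is zero. Hence
$\iota'^!\mathsf{G}_H=0$.

The same argument with the zero form gives $\iota'^!\mathsf{G}=0$, and
so $\iota'^!\mathsf{G}_{P-H}=0$. Since $\iota^!\pr_*=\pr_*\iota'^!$,
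the functor $\iota^!$ kills both $\pr_*\mathsf{G}$ and
$\pr_*\mathsf{G}_{P-H}$. The first complex has $\Mob_n$ as a direct
summand. The second is $(\Mob_n)_{P_n-\PP(V)}[2-2k]$, because $P-H$ is
a bundle of affine spaces of dimension $k-1$ over $P_n-\PP(V)$. The
lemma follows.
\end{proof}
\end{num}

\begin{num}
{\em Proof of Proposition \ref{pro:vanishing}.} If $n<2t$, then
$2\dim\PP(V)<\dim\PP(V)+2t$ and there is nothing to prove. Otherwise
Lemma \ref{lem:clean} gives
\[
 \RG(\PP(V),\Mob_n)\simeq\RG(\PP(V)-Z,\Mob_n).
\]
The variety $\PP(V)-Z$ is a union of $2t$ affine open subsets. By
Artin's vanishing theorem and the Mayer--Vietoris spectral sequence,
the cohomology of a constructible sheaf on it vanishes in degrees above
$\dim\PP(V)+2t-1$.
\end{num}

\section{Reduction to the stationary locus}\label{sec:phase}

We turn to Proposition \ref{pro:local}. A change of coordinate on
$\PP^1$ defined over $\Fb$ preserves its hypotheses, so we may assume
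that $\bar x\in\Omega^d$.

\begin{num}\label{num:analytic}
{\em Analytic cohomology.} Let $K=\Omega((\tau^{\mathbb{R}}))$ be the
field of Hahn series. It is complete and algebraically closed, its
residue field is $\Omega$, and $|K^\times|=\mathbb{R}_{>0}$. The letter
$L$ denotes an arbitrary complete algebraically closed real-valued
extension of $K$. Every point of a $K$-analytic space is the image of
an $L$-valued point for some $L$.

We use Berkovich's \'etale cohomology. If $S$ is a locally closed
subset of an analytic space, then $\RGC(S,\mathsf{G})$ means the
compactly supported cohomology of $\mathsf{G}_S$. We need the
localization triangle and the following facts from \cite{Be1}
Sections 5--7.
\begin{enumerate}
\item[(i)] The stalks of $f_!\mathsf{G}$ are the compactly supported
cohomology of the geometric fibres of $f$. If they all vanish, then
$\mathsf{G}$ has no compactly supported cohomology.
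\item[(ii)] If $\pr$ is the projection from a product with $j$ open
discs or affine lines, then the trace map gives
$\pr_!\pr^*\mathsf{G}\simeq\mathsf{G}[-2j]$. This isomorphism is
invariant under permutations of equal factors.
\item[(iii)] A closed disc is compact and has the cohomology of a
point.
\end{enumerate}

\begin{lem}\label{lem:average}
Let $w\in L^\times$. Let $S$ be a locally closed subset of the analytic
affine line over $L$, with coordinate $x$. Suppose that the points of
$S$ with values in any extension of $L$ are stable under all
translations by $\epsilon$ with $|w\epsilon|\leq1$. Then
$\RGC(S,\AS(wx))=0$.
\end{lem}
\begin{proof}
Let $E$ be the closed disc $|w\epsilon|\leq1$. Its covering
$u^p-u=w\epsilon$ is again a closed disc, so
$\RGC(E,\AS(w\epsilon))=0$ by (iii). Consider the sheaf
$\AS(w(x+\epsilon))$ on $E\times S$. Projecting to $S$, we see from
(i) that it has no compactly supported cohomology. The automorphism
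$(\epsilon,x)\mapsto(\epsilon,x+\epsilon)$ preserves $E\times S$, and
identifies this sheaf with the pullback of $\AS(wx)$ from $S$. By (i)
and (iii), the cohomology of that pullback is $\RGC(S,\AS(wx))$.
\end{proof}

Let $B$ be the open polydisc $|x_i-\bar x_i|<1$, $1\leq i\leq d$, over
$K$. Put $X=B\times\A^1$, with last coordinate $\lambda$, and put
$\Phi=\lambda F(x)$. The group $\Gamma$ acts on $X$ and fixes $\Phi$.

\begin{lem}\label{lem:tube}
The costalk in Proposition \ref{pro:local} is $\Gamma$-equivariantly
isomorphic to $\RGC(X,\AS(\Phi))[2]$.
\end{lem}
\begin{proof}
For a variety $Y$ over $\Omega$, let $Y_\eta$ be the generic fibre of
the formal completion of the constant family $Y\otimes K^\circ$. By
Berkovich's comparison theorem (\cite{Be2} Sections 4--5), the
cohomology of $Y_\eta$ is that of $Y$ with coefficients in the
algebraic nearby cycles. A constant family is locally acyclic by
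\cite{De1} Corollaire 2.16. Hence the natural map
$\RG(Y,\F_\ell)\to\RG(Y_\eta,\F_\ell)$ is an isomorphism.

Apply this to $\widetilde H$ and to $\widetilde H-\{\bar x\}$. Both
generic fibres are compact, and the complement of the second in the
first is $B\cap\{F=0\}$. So the costalk is
$\RGC(B\cap\{F=0\},\F_\ell)$.

Now project $X$ to $B$. The part where $F\neq0$ contributes nothing to
$\RGC(X,\AS(\Phi))$, by (i) and Lemma \ref{lem:average} with $S$ the
whole line. On the part where $F=0$ the sheaf is constant, and we
conclude by (ii).
\end{proof}
\end{num}

\begin{num}
{\em Moving one root.} For $J\subset\{1,\dots,d\}$ define a function on
$X$ by
\[
 w_J=\lambda\,\omega\Bigl(\prod_{i\notin J}(T-x_i)\Bigr).
\]
We write $w_i$ for $w_{\{i\}}$ and $J\cup i$ for $J\cup\{i\}$. Note
that $w_\emptyset=\Phi$. Replacing $x_i$ by $x_i+\epsilon$ leaves $w_J$
unchanged if $i\in J$, and otherwise has the effect
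\begin{equation}\label{eq:move}
 w_J\longmapsto w_J-\epsilon w_{J\cup i}.
\end{equation}
For distinct $i,l\notin J$, the linearity of $\omega$ gives
\begin{equation}\label{eq:difference}
 w_{J\cup l}-w_{J\cup i}=(x_l-x_i)\,w_{J\cup l\cup i}.
\end{equation}

\begin{definition}
Consider a point of $X$. If $|w_i|>1$, put $r_i=|w_i|^{-1}$ and
$\Cl(i)=\{j:|x_j-x_i|\leq r_i\}$. The index $i$ is {\em oscillating}
if $|w_i|>1$ and
\[
 |w_J|<r_i^{-\#J}\qquad\text{for all }J\subset\Cl(i)\text{ with }\#J\geq2.
\]
The point is {\em stationary} if no index is oscillating.

For $1\leq\nu\leq t$ put $I_\nu=\{i:\bar x_i=y_\nu\}$. We say that
$\nu$ is {\em quiet} if $|w_J|\leq1$ for all nonempty
$J\subset I_\nu$.
\end{definition}

Let $U_i\subset X$ be the locus where $i$ is oscillating. It is open.
Indeed, it is defined by $|w_i|>1$ together with one open condition for
each $J$ with $\#J\geq2$: either $|(x_j-x_i)w_i|>1$ for some $j\in J$,
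or $|w_J|<|w_i|^{\#J}$. The locus $Q_\nu$ where $\nu$ is quiet is
closed.

If $i$ is oscillating and $j\in\Cl(i)$, then \eqref{eq:difference}
gives $|w_j-w_i|<|w_i|$. Hence $r_j=r_i$ and $\Cl(j)=\Cl(i)$, and $j$
is oscillating too. So the clusters $\Cl(i)$ partition the set of
oscillating indices.

\begin{lem}\label{lem:perturb}
Consider a point of $X(L)$, a set of indices $I$, an index
$i\notin I$, a number $r>0$ and an element $\epsilon\in L$. Suppose
that $|w_J|\leq r^{-\#J}$ for all nonempty $J\subset I$, and that for
all $l\in I$
\[
 |\epsilon|<|x_l-x_i|,\qquad r\leq|x_l-x_i|,\qquad
 r|\epsilon w_i|<|x_l-x_i|.
\]
Then $|\epsilon w_{J\cup i}|<r^{-\#J}$ for all nonempty $J\subset I$.
\end{lem}
\begin{proof}
Write $J=J'\cup l$ with $l\notin J'$. By \eqref{eq:difference},
\[
 \epsilon w_{J\cup i}=\frac{\epsilon w_J}{x_l-x_i}
 -\frac{\epsilon w_{J'\cup i}}{x_l-x_i}.
\]
The first term has absolute value less than $r^{-\#J}$, by the first
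inequality. So does the second term: this is the third inequality if
$J'$ is empty, and otherwise follows from induction and the second
inequality.
\end{proof}

\begin{lem}\label{lem:invariance}
Replace $x_i$ by $x_i+\epsilon$ at a point of $X(L)$.

(1) If $i$ is oscillating and $|\epsilon|\leq r_i$, the set of
oscillating indices does not change.

(2) If $\nu$ is quiet, $i\in I_\nu$ and $|\epsilon|<1$, then neither
the set of oscillating indices nor the set of quiet indices changes.
Moreover, $\Phi$ changes by an element of absolute value less than $1$.
\end{lem}
\begin{proof}
In each case it suffices to show that no index loses its property.
The reverse move then satisfies the same hypotheses, so no index gains
it either.

(1) The quantities $w_i$ and $\Cl(i)$ do not change. By
\eqref{eq:move}, each $w_J$ with $\emptyset\neq J\subset\Cl(i)$ changes
by less than $r_i^{-\#J}$. So $i$ remains oscillating, and with it all
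of $\Cl(i)$.

Let $j\notin\Cl(i)$ be oscillating. For $l\in\Cl(j)$ we have
$l\notin\Cl(i)$ and $i\notin\Cl(l)$, so $|x_l-x_i|>\max(r_i,r_j)$.
Lemma \ref{lem:perturb} applies with $I=\Cl(j)$ and $r=r_j$. It shows
that each $w_J$ with $\emptyset\neq J\subset\Cl(j)$ changes by less
than $r_j^{-\#J}$. Thus $r_j$ and $\Cl(j)$ do not change, and $j$
remains oscillating.

(2) By \eqref{eq:move}, the index $\nu$ remains quiet, and $\Phi$
changes by $\epsilon w_i$, which has absolute value less than $1$. No
element of $I_\nu$ is oscillating, and $|x_l-x_i|=1$ for
$l\notin I_\nu$. For an oscillating $j$ we apply Lemma
\ref{lem:perturb} with $(I,r)=(\Cl(j),r_j)$, as above. For a quiet
$\nu'\neq\nu$ we apply it with $(I,r)=(I_{\nu'},1)$.
\end{proof}
\end{num}

\begin{num}
{\em Proof of Proposition \ref{pro:local}.} The genericity of the
$y_\nu$ and the value of $t$ enter only through the next statement,
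which is proved in Section \ref{sec:polar}.

\begin{proposition}\label{pro:terracini}
At every stationary point of $X(L)$, some $\nu$ is quiet.
\end{proposition}

We first remove the points that are not stationary. Consider the
locally closed set $U_i-\bigcup_{j<i}U_j$, and the projection that
forgets $x_i$. On a geometric fibre $w_i$ is constant, and $\Phi$ is
$-w_ix_i$ plus a constant. By Lemma \ref{lem:invariance} (1), Lemma
\ref{lem:average} applies to every nonempty fibre. So $\AS(\Phi)$ has
no compactly supported cohomology on these sets. If $N$ denotes the
stationary locus, which is closed and $\Gamma$-stable, it follows that
the restriction map
\[
 \RGC(X,\AS(\Phi))\longrightarrow\RGC(N,\AS(\Phi))
\]
is a $\Gamma$-equivariant isomorphism.

By Proposition \ref{pro:terracini}, the closed $\Gamma$-stable sets
$N\cap(Q_1\cup\dots\cup Q_\nu)$ exhaust $N$. Let $N_\nu$ be their
successive differences. By Lemma \ref{lem:tube}, it remains to show
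that $\sigma_\nu$ acts trivially on the compactly supported cohomology
of $\AS(\Phi)$ on $N_\nu$.

Let $\pr$ be the projection that forgets $x_{2\nu-1}$ and $x_{2\nu}$.
It has the section $x_{2\nu-1}=x_{2\nu}=y_\nu$. Let $S$ and $\Phi_0$ be
the pullbacks of $N_\nu$ and $\Phi$ along this section. By Lemma
\ref{lem:invariance} (2), we have $N_\nu=\pr^{-1}(S)$, and the function
$\Psi=\Phi-\pr^*\Phi_0$ satisfies $|\Psi|<1$ on $N_\nu$. On the open
set $|\Psi|<1$, the equation $u^p-u=\Psi$ has the
$\sigma_\nu$-invariant solution $u=-\sum_{j\geq0}\Psi^{p^j}$. Hence
\[
 \AS(\Phi)_{N_\nu}\simeq\pr^*\bigl(\AS(\Phi_0)_S\bigr),
\]
compatibly with $\sigma_\nu$. By \ref{num:analytic} (ii), $\sigma_\nu$
acts trivially on the compactly supported cohomology of the right side.
\end{num}

\section{Polar parts at stationary points}\label{sec:polar}

Fix a stationary point $(x,\lambda)\in X(L)$, and let $\kappa$ be the
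residue field of $L$. We call the $x_i$ {\em roots}, and count them
with multiplicity.

\begin{num}
{\em Polar parts.} Put $m=\prod_i(T-x_i)$. Let $A$ be the polynomial
part of $m\sum_{j=1}^d\lambda\omega(T^{j-1})T^{-j}$, and put $\xi=A/m$.
At infinity we have
\begin{equation}\label{eq:moments}
 \xi=\sum_{j=1}^d\lambda\omega(T^{j-1})T^{-j}+O(T^{-d-1}).
\end{equation}
So, for $\deg f<d$, the number $\lambda\omega(f)$ is the sum of the
residues of $f\xi\,\mathrm{d}T$ at the finite points.

In this section, discs are subsets of $L$ of radius $0<r\leq1$. Let $D$
be an open or closed disc with centre $a$ and radius $r$. We write
$n_D$ for the number of roots in $D$, and $\xi_D$ for the sum of the
principal parts of $\xi$ at the points of $D$. The Gauss norm
$|\cdot|_D$ on $L(T)$ is the multiplicative extension of
$|\sum c_j(T-a)^j|_D=\max|c_j|r^j$. We put
\[
 \theta_D=\frac1{r\,|m|_D}.
\]
A closed disc is partitioned into open discs of the same radius, its
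{\em residue discs}. They all have the same Gauss norm and the same
$\theta$ as the closed disc.

Choose $\varrho\in L$ with $|\varrho|=r$, and put $z=(T-a)/\varrho$. A
function of Gauss norm at most $1$ has a reduction in $\kappa(z)$. The
{\em leading term} of $f\neq0$ is the reduction of $f/c$, where
$|c|=|f|_D$. Suppose that the finite poles of $f$ lie in $D$. Then
$|f|_D$ is the largest absolute value of a coefficient in the expansion
of $f$ in powers of $z^{-1}$, and this expansion commutes with
reduction. If $D$ is open, its coefficients tend to zero.

\begin{lem}\label{lem:order}
Let $D$ be an open disc of radius $r$ with $n_D\geq1$, and put
$R=|\xi_D|_D/\theta_D$.

(1) We have $|w_J|\leq Rr^{-\#J}$ for every nonempty set $J$ of indices
of roots in $D$.

(2) If $R>1$, then the pole of the leading term of $\xi_D$ has order
at most $n_D-1$.
\end{lem}
\begin{proof}
Put $f_J=\prod_{i\notin J}(T-x_i)$. The finite poles of $f_J\xi$ lie
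in $D$, where $f_J(\xi-\xi_D)$ is regular. So $w_J$ is the sum of the
finite residues of $f_J\xi_D\,\mathrm{d}T$. Its absolute value is
therefore at most $r|f_J\xi_D|_D=Rr^{-\#J}$. This proves (1).

The leading term of $\xi_D$ has its only pole at $z=0$, of order at
most $n_D$. Suppose that the order is $n_D$, and let $x_i\in D$. The
leading term of $f_{\{i\}}$ is a polynomial that vanishes to order
exactly $n_D-1$ at $z=0$. So the leading term of $f_{\{i\}}\xi_D$ has a
simple pole, and $|w_i|=R/r$. If $R>1$, then $r_i<r\leq1$, so all roots
indexed by $\Cl(i)$ lie in $D$. For $J\subset\Cl(i)$ with $\#J\geq2$,
part (1) gives $|w_J|<(R/r)^{\#J}$. Thus $i$ is oscillating, contrary
to our assumption.
\end{proof}
\end{num}

\begin{num}
{\em A field of constants.} We shall measure how far the polar parts of
$\xi$ are from being defined over a small subfield.

\begin{lem}\label{lem:field}
There is an algebraically closed subfield $L_0\subset L$, containing
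$\Fb$ and $\lambda$ and with $|L_0^\times|=\mathbb{R}_{>0}$, such that:

(1) its residue field $\kappa_0$ has transcendence degree less than $t$
over $\Fb$;

(2) every open disc containing more than $p$ roots meets $L_0$;

(3) every element of $L$ has a closest point in $L_0$.
\end{lem}
\begin{proof}
Consider the index sets $\{i:x_i\in D\}$, for $D$ an open disc, that
have more than $p$ elements. Any two are nested or disjoint, so at most
$\lfloor d/(p+1)\rfloor$ of them are minimal. Choose one root from each
minimal set, and adjoin these roots and $\lambda$ to
$\Fb((\tau^{\mathbb{R}}))$. We have adjoined at most $t-1$ elements, so
the residue field of the resulting field $L_1$ has transcendence degree
at most $t-1$ over $\Fb$. Let $\kappa_0$ be its algebraic closure in
$\kappa$.

By Zorn's lemma, there is a maximal subfield $L_0$ of $L$ that contains
$L_1$ and has residue field contained in $\kappa_0$. By maximality it
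is algebraically closed, so its residue field is $\kappa_0$. It
satisfies (1) and (2).

Suppose that $c\in L$ has no closest point in $L_0$. For each
$a\in L_0$ there is $a'\in L_0$ with $|c-a'|<|c-a|$, and then
$(c-a)/(a'-a)$ has residue $1$. Factoring polynomials over $L_0$, we
see that $L_0(c)$ still has residue field $\kappa_0$. This contradicts
maximality.
\end{proof}

Let $a\in L_0$. If a rational function $f$ has the expansion
$\sum_{j\geq1}c_j(T-a)^{-j}$ at infinity, put
\[
 \delta_j(f;a,r)=r^{-j}\dist(c_j,L_0).
\]

\begin{definition}
An open disc $D$ of radius $r$ with $n_D\geq1$ is {\em controlled} if
it has a centre $a\in L_0$ such that the numbers
$\delta_j=\delta_j(\xi_D;a,r)$ satisfy, for every $j>n_D$,
\[
 \delta_j\leq\theta_D\qquad\text{or}\qquad
 \delta_j<\max(\delta_1,\dots,\delta_{n_D}).
\]
\end{definition}
\end{num}

\begin{num}
{\em Terracini's lemma on the tree of roots.} The next lemma is the
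tangent space computation at one vertex of the tree spanned by the
roots. The lemma after it passes along an edge.

\begin{lem}\label{lem:vertex}
Let $E$ be a closed disc with centre $a\in L_0$ and radius $r$, with
$n=n_E\geq1$. Suppose that every residue disc of $E$ that contains a
root and meets $L_0$ is controlled. Put
\[
 \beta=\max\bigl(\theta_E,\ \delta_1(\xi_E;a,r),\dots,\delta_n(\xi_E;a,r)\bigr).
\]
Then $\delta_j(\xi_E;a,r)\leq\beta$ for all $j$. Moreover,
$|\xi_D|_D\leq\beta$ for every residue disc $D$ of $E$ that does not
meet $L_0$.
\end{lem}
\begin{proof}
Let $D$ run over the residue discs of $E$ that contain a root. Call $D$
{\em fixed} if it meets $L_0$, and {\em moving} otherwise. Take
$\varrho\in L_0$ in the coordinate $z=(T-a)/\varrho$. Then $D$ reduces
to a point $z=b_D$, and $b_D\in\kappa_0$ if and only if $D$ is fixed.

For a moving $D$, put $\xi_D^0=0$. For a fixed $D$, expand
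$\xi_D=\sum c_j(T-a_D)^{-j}$ about a centre $a_D$ which shows that $D$
is controlled. Only finitely many $j$ satisfy $|c_j|r^{-j}>\theta_E$.
Replace each of those $c_j$ by a closest point of $L_0$, and the other
$c_j$ by zero. This defines $\xi_D^0\in L_0(T)$. Put
\[
 f=\sum_D(\xi_D-\xi_D^0),\qquad M=\max_D|\xi_D-\xi_D^0|_E .
\]
Since $\xi_E-f\in L_0(T)$, we have
$\delta_j(\xi_E;a,r)=\delta_j(f;a,r)\leq M$ for all $j$. So both
assertions will follow from $M\leq\beta$. We may assume that
$M>\theta_E$.

Choose $c\in L_0$ with $|c|=M$. Write the reduction of
$(\xi_D-\xi_D^0)/c$ as
\[
 \eta_D=\sum_{j\geq1}\eta_{D,j}(z-b_D)^{-j}.
\]
At least one $\eta_D$ is nonzero. They have the following properties.
\begin{itemize}
\item Suppose that $D$ is fixed and $\eta_{D,j}\neq0$. Then
$\delta_j(\xi_D;a_D,r)=M$, and no $\delta_{j'}(\xi_D;a_D,r)$ is larger.
As $D$ is controlled, $j\leq n_D$. Also $\eta_{D,j}\notin\kappa_0$,
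since otherwise $c_j$ would have a closer point in $L_0$.
\item Suppose that $D$ is moving and $\eta_D\neq0$. Then the pole of
$\eta_D$ has order $e_D\leq n_D-1$, by Lemma \ref{lem:order} (2).
Lemma \ref{lem:field} (2) gives $n_D\leq p$, so $1\leq e_D\leq p-1$.
\end{itemize}

Let $\kappa_1$ be the field generated over $\kappa_0$ by the $b_D$ and
the $\eta_{D,j}$, for those $D$ with $\eta_D\neq0$. It is finitely
generated, and it is strictly larger than the algebraically closed
field $\kappa_0$. So it has a nonzero derivation $\partial$ over
$\kappa_0$. Extend $\partial$ to $\kappa_1(z)$ by $\partial z=0$.

By the two properties above, $\partial\eta_D$ has a pole of order at
most $n_D$. The $\partial\eta_D$ are not all zero. Indeed, if
$\partial b_D\neq0$ for some $D$ with $\eta_D\neq0$, then $D$ is
moving, and the coefficient of $(z-b_D)^{-e_D-1}$ in $\partial\eta_D$
is $e_D\,\eta_{D,e_D}\,\partial b_D\neq0$. If $\partial$ kills all
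these $b_D$, then it does not kill all the $\eta_{D,j}$.

Put $\eta=\sum_D\eta_D$, which is the reduction of $f/c$. The $b_D$ are
distinct, so $\partial\eta$ is a nonzero rational function. It vanishes
at infinity and has at most $\sum n_D=n$ poles, counted with
multiplicity. Its order of vanishing $j$ at infinity therefore
satisfies $1\leq j\leq n$. The coefficient of $z^{-j}$ in $\eta$ is not
killed by $\partial$, so it does not lie in $\kappa_0$. This means that
$\delta_j(f;a,r)=M$. Hence $M\leq\beta$.
\end{proof}

\begin{lem}\label{lem:edge}
Every open disc $D$ that contains a root and meets $L_0$ is controlled.
\end{lem}
\begin{proof}
We use induction on $n=n_D$. Let $r$ be the radius of $D$. Choose a
root $x_l\in D$ and a point $a\in L_0$ closest to $x_l$. Then $a\in D$.
Put $r_0=\max_{x_i\in D}|x_i-a|$, so that $r_0<r$. If $r_0=0$, then
$\xi_D$ is a polynomial of degree at most $n$ in $(T-a)^{-1}$, and we
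are done.

Otherwise let $E$ be the closed disc with centre $a$ and radius $r_0$,
so that $\xi_E=\xi_D$. No residue disc of $E$ that meets $L_0$ contains
all $n$ roots. Indeed, such a disc would contain $a$, by the choice of
$a$, and this contradicts the definition of $r_0$. By induction, Lemma
\ref{lem:vertex} applies to $E$. For all $j$ it gives
\[
 \delta_j(\xi_D;a,r_0)\leq\max\bigl(\theta_E,\
 \delta_1(\xi_D;a,r_0),\dots,\delta_n(\xi_D;a,r_0)\bigr).
\]
Put $u=r_0/r<1$. Passing from $r_0$ to $r$ multiplies $\delta_j$ by
$u^j$. Since $|m|_E=u^n|m|_D$, we also have
$\theta_D=u^{n+1}\theta_E$. For $j>n$ it follows that
\[
 \delta_j(\xi_D;a,r)\leq\max\bigl(\theta_D,\
 u\,\delta_1(\xi_D;a,r),\dots,u\,\delta_n(\xi_D;a,r)\bigr).
\]
So $D$ is controlled.
\end{proof}
\end{num}

\begin{num}
{\em Proof of Proposition \ref{pro:terracini}.} Let $E$ be the closed
unit disc with centre $0$. Then $n_E=d$, $\xi_E=\xi$ and $\theta_E=1$.
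By Lemma \ref{lem:edge}, Lemma \ref{lem:vertex} applies to $E$. The
first $d$ coefficients in \eqref{eq:moments} lie in $L_0$, because
$\omega$ is defined over $\Fb$ and $\lambda\in L_0$. Hence $\beta=1$.

The $t$ elements $y_\nu$ are algebraically independent over $\Fb$. By
Lemma \ref{lem:field} (1), one of them does not lie in $\kappa_0$. Its
residue disc $D$ does not meet $L_0$, so $|\xi_D|_D\leq1$. Lemma
\ref{lem:order} (1) now gives $|w_J|\leq1$ for every nonempty
$J\subset I_\nu$, which says that $\nu$ is quiet.

This completes the proofs of Propositions \ref{pro:local} and
\ref{pro:vanishing}, and with them those of Theorem \ref{the:bohr} and
the Main Theorem.\qed
\end{num}

\end{document}
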